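\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{prob}{Problem}
\newenvironment{restate}[1]{\par\medskip\noindent\textbf{#1.} }{\par\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\gZ}{g_{\Z}}
\newcommand{\sh}{\widehat{\sigma}}
\newcommand{\Bl}{\mathrm{Bl}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{An Optimal Upper Bound on the Stable $4$-Genus of Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $\Z$-slice genus of every knot is given, with an error less than $8$, by an explicit formula in the Levine--Tristram signatures and the local ranks of the Alexander module. It follows that the signature function determines the topological $4$-genus up to the bridge number plus $7$, and that it determines the stable $4$-genus exactly for a large class of knots. We also prove that the resulting upper bound on the stable $4$-genus is optimal for every Seifert form, and that every Seifert form is realized by a knot whose $4$-genus equals its $\Z$-slice genus. This answers a question of Feller and Lewark for knots.
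\end{abstract}

\maketitle

\section{Introduction}

The \emph{stable $4$-genus} of a knot $K$ was defined by Livingston \cite{livstable} as
\[
g_{st}(K)=\lim_{n\to\infty}\frac{g_4(nK)}{n}.
\]
Here $nK$ is the connected sum of $n$ copies of $K$, and $g_4$ is the least genus of an oriented locally flat surface in $B^4$ bounded by the knot. Lower bounds on $g_{st}$ come from Levine--Tristram signatures and from Casson--Gordon invariants \cite{livstable,iltgen}. Upper bounds have been obtained from explicit band moves, or from Freedman's disc theorem and suitable subgroups of the Seifert form \cite{baader,bl,iltgen}, and they are often far from the lower ones.

All bounds of the latter kind are bounds on the \emph{$\Z$-slice genus} $\gZ(K)\geq g_4(K)$, the least genus of a surface whose complement has infinite cyclic fundamental group. Feller and Lewark \cite{fl1,fl2} proved that $\gZ$ equals their algebraic genus, and so depends only on the Seifert form. Their description is a minimum over infinitely many matrices. In this paper we evaluate this minimum up to a universal constant, and we show that no better upper bound on $g_4$ can be read off from the Seifert form.

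Let $\Lambda=\Z[t^{\pm1}]$, let $A_K$ be the Alexander module of $K$, and let $V$ be a Seifert matrix. For $\omega\in S^1\setminus\{1\}$, write $\sigma_\omega(K)$ and $\eta_\omega(K)$ for the signature and the nullity of $(1-\omega)V+(1-\overline\omega)V^\top$. We do not average $\sigma_\omega$ at roots of the Alexander polynomial $\Delta_K$. Set
\begin{gather*}
\sh(K)=\max_{\Delta_K(\omega)\neq0}|\sigma_\omega(K)|,\qquad
r(K)=\max_{\mathfrak m}\ \dim_{\Lambda/\mathfrak m}A_K/\mathfrak mA_K,\\
\mu(K)=\max\Big\{r(K),\ \max_{\omega\neq1}\big(|\sigma_\omega(K)|+\eta_\omega(K)\big)\Big\},
\end{gather*}
where $\mathfrak m$ runs over the maximal ideals of $\Lambda$.

\begin{restate}{Theorem \ref{mainthm} (Main Theorem)}
For every knot $K$,
\[
\frac{\mu(K)}2\leq \gZ(K)<\frac{\mu(K)}2+8
\qquad\text{and}\qquad
\frac{\sh(K)}2\leq g_{st}(K)\leq\frac{\mu(K)}2.
\]
\end{restate}

The content of the theorem lies in the two upper bounds. The next result shows that they are as good as the Seifert form allows.

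\begin{restate}{Theorem \ref{optthm}}
Let $V$ be a Seifert matrix of size $2h$ and let $N\geq1$. There is a knot $K$ with Seifert matrix $V$ such that $g_4(nK)=\gZ(nK)$ for all $n\leq N$, and
\[
g_{st}(K)\geq\frac{\mu(K)}2-\frac{2h}N.
\]
\end{restate}

Feller and Lewark \cite{fl1} asked whether the algebraic genus is the best upper bound on $g_4$ that depends only on the Seifert form. The case $N=1$ answers this affirmatively for knots. In fact, we obtain the full list of $4$-genera that a Seifert form permits.

\begin{restate}{Corollary \ref{corrange}}
Let $V$ be a Seifert matrix of size $2h$, and let $a$ be the maximal rank of a subgroup of $\Z^{2h}$ on which $V$ vanishes. The $4$-genera of the knots with Seifert matrix $V$ are exactly the integers from $h-a$ to $\gZ(V)$.
\end{restate}

For many knots $r(K)$ is small compared with the genus. In that case the main theorem says that signatures account for nearly all of the $4$-genus.

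\begin{restate}{Corollary \ref{corbridge}}
If $K$ has bridge number $b$, then
\[
0\leq g_4(K)-\frac{\sh(K)}2<r(K)+8\leq b+7.
\]
\end{restate}

\begin{restate}{Corollary \ref{corexact}}
Suppose that all roots of $\Delta_K$ on $S^1$ are simple. If $r(K)\leq\sh(K)$, then $g_{st}(K)=\sh(K)/2$. This applies in particular if $K$ has bridge number at most $3$ and $\Delta_K$ has a root on $S^1$.
\end{restate}

Livingston \cite[Question 6]{livstable} asked for the unit ball of $g_{st}$ on the span of some pair of torus knots whose parameters all exceed $2$. We determine it on spans of arbitrarily large dimension.

\begin{restate}{Corollary \ref{cortorus}}
Let $T(p_1,q_1),\dots,T(p_s,q_s)$ be non-trivial torus knots for which the products $p_iq_i$ are pairwise coprime. Then $g_{st}=\sh/2$ on the subgroup of the concordance group that they generate.
\end{restate}

For the twist knots $K_n$, Iltgen \cite{iltgen} proved that $g_{st}(K_n)\geq\frac12-\frac6{2n+7}$. He obtained $g_{st}(K_n)\leq\frac12$ when $x^2-(4n+1)y^2=-1$ has an integer solution, and he left open which $n$ satisfy this bound. The general bound was $\frac23$, due to Baader and Lewark \cite{bl}.

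\begin{restate}{Corollary \ref{cortwist}}
For all $m,n\geq1$ we have $g_4(mK_n)<m/2+8$. Hence $g_{st}(K_n)\leq\frac12$ for every $n$, and $g_{st}(K_n)\to\frac12$ as $n\to\infty$.
\end{restate}

Let us describe the closest earlier work. Borodzik and Friedl \cite{bf1,bf2} studied the least size of a hermitian matrix presenting the Blanchfield form. They computed it over $\mathbb R[t^{\pm1}]$ in terms of $\sigma_\omega$ and $\eta_\omega$, and our lower bound on $\gZ$ is in essence theirs. Livingston \cite{livrank} determined the least rank of a class in the Witt group of $\Q(t)$ modulo torsion. Both results concern coefficients in a field, whereas the construction of a surface requires a matrix over $\Lambda$. We pass to $\Lambda$ by a version of the strong approximation argument of Eichler and Kneser. The error is bounded because of Suresh's theorem \cite{suresh} on the third Galois cohomology group of function fields over number fields.

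The case $\gZ(V)=N=1$ of the equality in Theorem \ref{optthm} goes back to Livingston \cite{livseifert} and T.~Kim \cite{kim}, and further cases were proved in \cite{fl1} with Gilmer's bound \cite{gilmer}. Like these authors, we tie knots of large signature into the bands of a Seifert surface. We then use $L^2$-signatures as in Cha \cite{cha} and Cha--Orr \cite{chaorr}. The additional step is Proposition \ref{propsurface}: any surface whose exterior kills the Alexander module has genus at least $\gZ$.

Our results do not give the exact stable $4$-genus of the twist knots. Nor do they decide Livingston's question of whether $g_{st}(K)=0$ forces $K$ to be torsion. They leave the following case in particular.

\begin{prob}
Is $g_{st}(K_n)=\frac12$ for some $n\geq3$?
\end{prob}

\subsection{Smooth vs.\ topological setting}

Our upper bounds rest on Freedman's theorem and fail in the smooth category. For example, a sum of $n$ positive untwisted Whitehead doubles of the right-handed trefoil has $\mu=0$ and smooth $4$-genus $n$. The lower bounds on $g_4$ and $g_{st}$ hold in both categories.

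\subsection{Organization}

Section \ref{secprelim} translates the $\Z$-slice genus into the language of hermitian lattices and recalls what we need about $L^2$-signatures. The main theorem is proved in Section \ref{secmain}, and its optimality in Section \ref{secopt}. Section \ref{secex} contains the applications.

\section{Preliminaries}\label{secprelim}

For standard facts about quadratic and hermitian forms we refer to \cite{ekm,scharlau}.

\subsection{Lattices and linking forms}

Give $\Lambda$ the involution $\overline t=t^{-1}$, and put
\[
z=(1-t)^{-1},\qquad R=\Lambda[z]=\Z[z,z^{-1},(1-z)^{-1}],\qquad y=z\overline z.
\]
The advantage of $R$ is the identity $z+\overline z=1$. The subring fixed by the involution is $\Z[y^{\pm1}]$, and $z^2-z+y=0$. We write $R_k=R\otimes k$ for $k=\Q$, $\F_p$ or $\Z_{(p)}$.

Let $S$ be one of $\Lambda$, $R$, $R_k$. These rings are regular of dimension at most two. So a finitely generated torsion-free $S$-module is projective if and only if it is the intersection of its localizations at the primes of height one. Finitely generated projective $\Lambda$-modules are free \cite{swan}.

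An \emph{$S$-lattice} is a finitely generated projective module $M$ with a hermitian form $\ip{\cdot}{\cdot}$ that is non-singular over the field of fractions $Q(S)$. Our forms are linear in the second variable. The dual lattice is
\[
M^\#=\{x\in M\otimes Q(S)\mid\ip Mx\subset S\},
\]
and $M$ is \emph{unimodular} if $M^\#=M$. The \emph{discriminant form} of $M$ is the induced $Q(S)/S$-valued form on $M^\#/M$.

Suppose that $S$ has characteristic zero. We say that $M$ \emph{presents} $K$ if its discriminant form is isometric to the Blanchfield form $\Bl_K$ on $A_K\otimes S$. Recall that $\Bl_K$ is non-singular and that $1-t$ acts invertibly on $A_K$. Setting $t=\omega\in S^1\setminus\{1\}$ gives a complex hermitian form $M(\omega)$. We call $M$ \emph{balanced} if $M(\omega)$ has signature zero for all $\omega$ near $1$.

A Seifert matrix $V$ of $K$ defines the free $R$-lattice $M_V$ with matrix $\overline zV+zV^\top$. This lattice presents $K$; see \cite{fp}. Other conventions change $\Bl_K$ by a sign or by conjugation, which affects none of our statements. The form $M_V(\omega)$ is a positive multiple of the Levine--Tristram form, so $M_V$ is balanced.

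\begin{lem}\label{lemcompare}
Let $M$ be a balanced $R_\Q$-lattice presenting $K$. For every $\omega\neq1$, the form $M(\omega)$ has signature $\sigma_\omega(K)$ and nullity $\eta_\omega(K)$.
\end{lem}

\begin{proof}
This is known; compare \cite{bf1}. Put $M'=M_V\otimes\Q$. Let $U\subset M^\#\perp(-M')^\#$ be the preimage of the graph of an isometry of discriminant forms. Then $U$ is a unimodular lattice. The diagonal copy $D$ of $M'$ in $M'\perp U$ is totally isotropic. Since $U\to M'^\#$ is onto, every linear functional on $D$ is given by pairing with an element of $M'\perp U$. Moreover $D^\perp/D\cong M$. It follows that $M'\perp U\cong M\perp U'$ with $U'$ unimodular. A unimodular lattice has zero nullity and constant signature on $S^1\setminus\{1\}$. As $M$ and $M'$ are balanced, the signatures of $U$ and $U'$ agree.
\end{proof}

\begin{lem}\label{lemextend}
Every $R$-lattice $M$ presenting $K$ has the form $M'\otimes R$ for a free $\Lambda$-lattice $M'$ presenting $K$.
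\end{lem}

\begin{proof}
Diagonalize the form over $\Q(t)$. The diagonal entries lie in $\Q(y)$, so they have even order at $t=1$. After multiplying the basis vectors by powers of $1-t$, we may assume that these entries are units of $\Lambda_{(t-1)}$. Let $P$ be the $\Lambda_{(t-1)}$-span of this basis, and put $M'=M\cap P$.

The module $M'$ is finitely generated and is the intersection of its localizations at height one, so it is free. It satisfies $M'\otimes R=M$, and its form takes values in $R\cap\Lambda_{(t-1)}=\Lambda$. Its determinant is prime to $t-1$, and hence equals $\Delta_K$ up to a unit of $\Lambda$. Since $\Delta_K(1)=\pm1$, inverting $1-t$ does not change the discriminant form of $M'$.
\end{proof}

The following theorem is our only source of surfaces.

\begin{thm}[Feller--Lewark {\cite[Theorem 1.1]{fl2}}]\label{thmfl}
A knot $K$ bounds an oriented locally flat surface of genus $g$ in $B^4$ with complement of fundamental group $\Z$ if and only if $\Bl_K$ is presented by a hermitian matrix $H(t)$ of size $2g$ over $\Lambda$ such that $H(1)$ has signature zero.
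\end{thm}

Together with Lemma \ref{lemextend}, this gives the version that we will use.

\begin{cor}\label{corfl}
The least rank of a balanced $R$-lattice presenting $K$ is $2\gZ(K)$.
\end{cor}

\subsection{$L^2$-signatures}

Let $Y_K$ denote the zero surgery on $K$. For a homomorphism $\varphi\colon\pi_1(Y_K)\to\Gamma$, let $\rho(K,\varphi)$ be the Cheeger--Gromov invariant. If $\varphi$ extends over a compact oriented topological $4$-manifold bounded by $Y_K$, then $\rho(K,\varphi)$ is its $L^2$-signature minus its ordinary signature. We need four facts.

\begin{enumerate}
\item[(R1)] For each knot $K$ there is a constant $C$ with $|\rho(K,\varphi)|\leq C$ for all $\varphi$ \cite{cheegergromov}.
\item[(R2)] If $\varphi$ has infinite cyclic image, then $\rho(K,\varphi)$ is the average of $\sigma_\omega(K)$ over $S^1$. If the image is cyclic of prime-power order $d$, it is the average over the $d$-th roots of unity, where $\sigma_1=0$. If the image is trivial, it is zero \cite{cot,chaorr}.
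\item[(R3)] Let $\Gamma$ have a subnormal series whose factors are abelian and have no torsion prime to $p$. If $(X,X')$ is a pair of finite complexes over $\Gamma$ with $H_i(X,X';\F_p)=0$ for $i\leq1$, then its $L^2$-Betti numbers vanish for $i\leq1$ \cite[Section 6]{chaorr}.
\item[(R4)] Let $K'$ be obtained from $K$ by tying a knot $J$ into the strands that pass through an unknotted curve $\gamma$. Suppose that $\varphi\colon\pi_1(Y_{K'})\to\Gamma$ kills the longitude of $J$. Suppose also that $\varphi(\gamma)$ has infinite order, or that $\varphi$ is abelian on the exterior of $J$. Then $\rho(K',\varphi)=\rho(K,\varphi_K)+\rho(J,\varphi_J)$ for the induced homomorphisms.
\end{enumerate}

For (R4), use the cobordism of \cite[Section 2]{chl}, obtained by gluing $Y_K\times I$ to $Y_J\times I$ along a solid torus with core $\gamma$. Under either hypothesis, the kernel of $H_1(\gamma)\to H_1(Y_J)$ has dimension zero, both rationally and with von Neumann coefficients. By Mayer--Vietoris, the second homology of the cobordism comes from its boundary up to dimension zero. So both of its signatures vanish.

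\section{Main Result}\label{secmain}

By Corollary \ref{corfl}, we have to show that a lattice of large rank can be made smaller. We will split off hyperbolic planes.

\begin{dfn}
A vector $v$ in a hermitian module over an $R$-algebra with involution is \emph{split} if $\ip vv=0$ and $\ip vw=1$ for some vector $w$.
\end{dfn}

In this situation, $v$ and $w-z\ip ww v$ span a hyperbolic plane. This plane is an orthogonal summand. Removing it changes neither the discriminant form nor the signatures. We begin with the observation that split vectors can be lifted.

\begin{lem}\label{lemhensel}
Let $M$ be a free hermitian module of finite rank over an $R$-algebra that is complete with respect to an ideal $I=\overline I$. Then every split vector of $M/IM$ lifts to a split vector of $M$.
\end{lem}

\begin{proof}
Let $v$ be any lift. By completeness there is a $w$ with $\ip vw=1$. Put $v'=v-z\ip vv w$. Since $z+\overline z=1$, we have $\ip{v'}{v'}=y\ip vv^2\ip ww$. Iterating this step gives a sequence that converges to a split vector.
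\end{proof}

We now work over three successively smaller rings, starting with $\Q(t)$. Put $F=\Q(y)$. Let $W(F)$ be its Witt ring of quadratic forms, and let $I^n(F)$ be the $n$-th power of the fundamental ideal.

\begin{lem}\label{lemtorsion}
Every torsion element of $I^3(F)$ is represented by a quadratic form of dimension at most $16$.
\end{lem}

\begin{proof}
The field $F'=F(\sqrt{-1})$ has $2$-cohomological dimension $3$. Hence $I^4(F')=0$ and $I^3(F')\cong H^3(F',\Z/2)$. Suresh \cite{suresh} proved that every element of $H^3(E,\Z/2)$ is a symbol when $E$ is the function field of a curve over a totally imaginary number field. So every element of $I^3(F')$ is represented by a Pfister form of dimension $8$.

Since $I^4(F')=0$, the group $I^4(F)$ is torsion-free \cite[\S35]{ekm}. A torsion element $q\in I^3(F)$ therefore satisfies $2q=0$. The sequence
\[
I^3(F')\xrightarrow{\ \text{transfer}\ }I^3(F)\xrightarrow{\ 2\ }I^4(F)
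\]
is exact \cite[\S40]{ekm}. Thus $q$ is the transfer of a form of dimension $8$.
\end{proof}

\begin{lem}\label{lemfield}
Let $H(t)$ be a hermitian matrix of size $m$ over $\Lambda$. Suppose that $H(\omega)$ has at least $8$ positive and at least $8$ negative eigenvalues for every $\omega\in S^1$. Then over $\Q(t)$, the form $H$ contains three orthogonal hyperbolic planes.
\end{lem}

\begin{proof}
For fixed $\omega$, consider the $8$-tuples in $\C^m$ whose Gram matrix under $H(\omega)$ is positive definite. They form a non-empty open set. It is connected, since it deformation retracts onto the $8$-frames in a maximal positive definite subspace.

Divide the upper half of $S^1$ into arcs, on each of which one constant tuple is positive definite. On the arcs containing $\pm1$ we take real tuples. At a common endpoint, join the two tuples by a path of positive definite ones. This path remains positive definite for nearby $\omega$, so the tuples can be spliced into a continuous family. Extend it to $S^1$ by complex conjugation. Its Fourier coefficients are then real, so it can be approximated uniformly by Laurent polynomials with rational coefficients.

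This yields $8$ vectors over $\Q[t^{\pm1}]$ whose Gram matrix is positive definite on all of $S^1$. In the same way we find $8$ vectors with negative definite Gram matrix. Let $U$ be the $\Q(t)$-span of these $16$ vectors. By Gram--Schmidt, $U\cong\langle a_1,\dots,a_{16}\rangle$ with $a_i\in F$, where eight of the $a_i$ are positive on $S^1$ and eight are negative on $S^1$.

We have $\Q(t)=F(\sqrt d)$ with $d=1-4y$, and $S^1\setminus\{\pm1\}$ maps onto the half-line where $d<0$. The quadratic form $v\mapsto\ip vv$ on the $F$-vector space $U$ is
\[
q=\langle1,-d\rangle\otimes\langle a_1,\dots,a_{16}\rangle.
\]
Put $a=a_1\cdots a_{16}$ and $q_0=\langle1,-d\rangle\otimes\langle1,-a\rangle$. Then $q-q_0\in I^3(F)$. In an ordering of $F$ with $d<0$, each $a_i$ has the sign that it has on $S^1$. So $q$ and $q_0$ have signature zero in every ordering, and $q-q_0$ is torsion by Pfister's local-global principle.

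By Lemma \ref{lemtorsion}, the anisotropic part of $q$ has dimension at most $20$. The anisotropic part of the hermitian space $U$ therefore has dimension at most $10$, and $U$ contains three orthogonal hyperbolic planes.
\end{proof}

Next come the principal ideal domains $R_\Q$ and $R_{\F_p}$.

\begin{lem}\label{lempid}
Let $k=\Q$ or $\F_p$, and let $M$ be an $R_k$-lattice that is isotropic over $k(t)$. Suppose that its Gram matrix has rank at least $5$ modulo every maximal ideal. If $k=\Q$, suppose also that $M(\omega)$ takes both signs for every $\omega\neq1$. Then $M$ contains a split vector.
\end{lem}

\begin{proof}
Let $\mathfrak p$ be a prime of $k[y^{\pm1}]$ dividing the determinant of $M$. Let $\widehat R$ be the $\mathfrak p$-adic completion of $R_k$, and let $I$ be its Jacobson radical. We claim that $M\otimes\widehat R/I$ has a split vector. There are three cases.

If $\widehat R/I$ is a product of two fields exchanged by the involution, the form amounts to a bilinear pairing of rank at least $5$ between two vector spaces. Take one vector in each space, both outside the kernels, that pair to zero.

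If $\widehat R/I$ is a finite field, pass to a complement of the radical of the form. There $v\mapsto\ip vv$ is a quadratic form in at least $5$ variables over the fixed field, so it has a non-trivial zero.

If $\widehat R/I$ is a number field, we obtain such a quadratic form in the same way. At a real place of the fixed field it is either hyperbolic or the non-degenerate part of $M(\omega)$ for some $\omega\neq1$. In both cases it is indefinite, so it has a non-trivial zero by the Hasse--Minkowski theorem. This proves the claim.

By Lemma \ref{lemhensel}, there is a split vector $v_{\mathfrak p}\in M\otimes\widehat R$. Since $k(t)/k(y)$ is separable, the equation $\ip vv=0$ defines a smooth projective quadric over $k(y)$. It has a rational point, so it is a rational variety and satisfies weak approximation. We can therefore find an isotropic $v\in M\otimes k(t)$ that is close to $v_{\mathfrak p}$ for each of the finitely many $\mathfrak p$. At the primes of $R_k$ above these $\mathfrak p$, the vector $v$ is integral and $\ip vM$ is the unit ideal.

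Rescale $v$ to a primitive vector of $M$. The scalar is a unit at the primes just considered. At every other prime $M$ is unimodular, so $\ip vM$ is the unit ideal there too. Hence $v$ is split.
\end{proof}

It remains to combine the solutions over $\Q$ and over $\F_p$.

\begin{prop}\label{mainprop}
Let $M$ be a balanced $R$-lattice presenting $K$, of rank $m\geq\mu(K)+16$. Then $M$ contains a split vector.
\end{prop}

\begin{proof}
By Lemma \ref{lemextend}, $M$ is given by a hermitian matrix $H(t)$ over $\Lambda$ that presents $K$. The matrix $H(1)$ is unimodular of signature zero. For $\omega\neq1$, Lemma \ref{lemcompare} shows that the numbers of positive and of negative eigenvalues of $H(\omega)$ are
\[
\tfrac12\big(m-\eta_\omega(K)\pm\sigma_\omega(K)\big)\geq8.
\]
Modulo any maximal ideal, and hence modulo any prime ideal, $H$ has rank at least $m-r(K)\geq16$.

\medskip
\noindent\emph{Step 1: a splitting away from finitely many primes.}
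By Lemma \ref{lemfield}, $M$ has Witt index at least $3$ over $\Q(t)$. So we can apply Lemma \ref{lempid} over $R_\Q$ three times, each time removing a hyperbolic plane. Clearing denominators, we obtain an even integer $D$ and three mutually orthogonal hyperbolic pairs $(e_i,f_i)$ in $M[1/D]$.

\medskip
\noindent\emph{Step 2: solutions at the remaining primes.}
Let $p$ divide $D$. Since $\Delta_K(1)=\pm1$, the module $M/pM$ is an $R_{\F_p}$-lattice. It is isotropic over $\F_p(t)$, because every quadratic form in at least $5$ variables over $\F_p(y)$ has a non-trivial zero. Let $\widehat R_p$ be the $p$-adic completion of $R$. Lemmas \ref{lempid} and \ref{lemhensel} give a split vector $v_p\in M\otimes\widehat R_p$.

\medskip
\noindent\emph{Step 3: the ring $B_p=\widehat R_p[1/p]$ is Euclidean.}
Scale a non-zero $f\in B_p$ by a power of $p$ so that it lies in $\widehat R_p\setminus p\widehat R_p$. Then put $\delta(f)=\dim_{\F_p}\widehat R_p/(p,f)$. This quotient has the basis $1,z,\dots,z^{\delta(f)-1}$. By successive approximation, every element of $\widehat R_p$ is congruent modulo $f$ to a polynomial $s\in\Z_p[z]$ of degree less than $\delta(f)$. Either $s=0$, or $\delta(s)\leq\deg s<\delta(f)$.

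\medskip
\noindent\emph{Step 4: moving $v_p$ to $e_3$.}
For $e\in\{e_i,f_i\}$ and $w$ orthogonal to both $e_i$ and $f_i$, consider the Eichler transvection
\[
T(e,w)x=x+\ip wx e-\ip ex w-\tfrac12\ip ww\ip ex e.
\]
It is an isometry with inverse $T(e,-w)$. We claim that a product of such transvections of $M\otimes B_p$ takes $v_p$ to $e_3$.

Let $a_i$ and $b_i$ denote the coefficients of $e_i$ and $f_i$ in a vector. For $i\neq j$, the transvection $T(e_i,cf_j)$ acts by
\[
b_j\mapsto b_j-cb_i,\qquad a_i\mapsto a_i+\overline ca_j.
\]
By the Euclidean algorithm we can arrange that $b_2=b_3=0$. Using only the indices $2$ and $3$, we can then also arrange that $a_3=0$. The resulting vector $u$ is split and orthogonal to $e_3$ and $f_3$. Choose $w$ orthogonal to $e_3$ and $f_3$ with $\ip wu=1$. Then
\[
T(e_3,w)u=u+e_3,\qquad T(f_3,u)(u+e_3)=e_3,
\]
which proves the claim.

\medskip
\noindent\emph{Step 5: approximation.}
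Put $B=\prod_{p\mid D}B_p$. A transvection over one factor extends to $B$ by taking $w=0$ in the others. So the family $(v_p)_p\in M\otimes B$ is the image of $e_3$ under a finite product of transvections.

The ring $R[1/D]$ is dense in $B$. Replace each parameter $w$ in this product by a nearby vector of $M[1/D]$ that is orthogonal to the same hyperbolic pair. Let $v$ be the image of $e_3$ under the new product. Then $v$ is a split vector of $M[1/D]$. If the approximations are close enough, $v-v_p\in p(M\otimes\widehat R_p)$ for every $p\mid D$.

It follows that $v\in M$. The ideal $\ip vM\subset R$ contains a power of $D$, and it is the unit ideal modulo each $p\mid D$. Hence it equals $R$, and $v$ is split in $M$.
\end{proof}

\begin{thm}[Main Theorem]\label{mainthm}
For every knot $K$,
\[
\frac{\mu(K)}2\leq \gZ(K)<\frac{\mu(K)}2+8
\qquad\text{and}\qquad
\frac{\sh(K)}2\leq g_{st}(K)\leq\frac{\mu(K)}2.
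\]
\end{thm}

\begin{proof}
Let $M$ be a balanced $R$-lattice of least rank presenting $K$. By Corollary \ref{corfl}, its rank is $2\gZ(K)$. This rank is at least $r(K)$, since $A_K$ is a quotient of $M^\#$. It is at least $|\sigma_\omega(K)|+\eta_\omega(K)$ by Lemma \ref{lemcompare}. If it were at least $\mu(K)+16$, then Proposition \ref{mainprop} would let us remove a hyperbolic plane, contradicting minimality. This proves the first two inequalities.

Since $\mu(nK)=n\mu(K)$, we get $g_4(nK)\leq\gZ(nK)<n\mu(K)/2+8$. The Murasugi--Tristram inequality, which holds for locally flat surfaces \cite{powell}, gives $g_4(nK)\geq n\sh(K)/2$. Divide by $n$ and let $n$ tend to infinity.
\end{proof}

\section{Optimality}\label{secopt}

We first show that a surface which kills the Alexander module is no more efficient than a surface with infinite cyclic group. No assumption is made on the fundamental group or on the Alexander module of its exterior.

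\begin{prop}\label{propsurface}
Let $S=R$ or $S=R_{\Z_{(p)}}$. Let $W$ be the exterior of a connected oriented locally flat surface $\Sigma\subset B^4$ of genus $g$ with boundary $K$. If the map $A_K\otimes S\to H_1(W;S)$ is zero, then $K$ is presented by a balanced $S$-lattice of rank $2g$.
\end{prop}

\begin{proof}
All homology is taken with twisted coefficients in $S$. The boundary $\partial W$ is the union of the exterior of $K$ and $\Sigma\times S^1$. The second piece and its boundary are acyclic, because $1-t$ is a unit. So the homology of $\partial W$ is $A=A_K\otimes S$, concentrated in degree $1$. By hypothesis there is an exact sequence
\[
0\to H_2(W)\to H_2(W,\partial W)\xrightarrow{\ \partial\ }A\to0.
\]
Since $H_1(W;\Z)\cong\Z$, the module $H_1(W)$ is torsion, and by duality so is $H_3(W)$. Hence $E=H_2(W)\otimes\Q(t)$ has dimension $\chi(W)=2g$. Its intersection form is non-singular. For a suitable choice of sign, this form and the Blanchfield form are related by the usual formula
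\begin{equation}\label{eqbl}
\Bl_K(\partial x,\partial x')=\ip x{x'}\bmod S,\qquad x,x'\in H_2(W,\partial W).
\end{equation}

Let $M_0\subset M_1\subset E$ be the images of $H_2(W)$ and $H_2(W,\partial W)$. If $x$ is a torsion element of $H_2(W,\partial W)$, then $\partial x$ pairs trivially with all of $A$ by \eqref{eqbl}, so $\partial x=0$. Thus $M_1/M_0\cong A$.

Let $M$ be the intersection of the localizations of $M_0$ at the primes of height one. It is an $S$-lattice of rank $2g$, and $M_1\subset M^\#$. After localizing at a prime of height one, we have $M_0=M$ by definition. We then also have $M_1=M^\#$, by Poincar\'e duality and the universal coefficient theorem over a discrete valuation ring. So the map
\[
A=M_1/M_0\longrightarrow M^\#/M
\]
is an isomorphism at each such prime, and it preserves the forms by \eqref{eqbl}.

Since $\Bl_K$ is non-singular, this map embeds $A$ as an orthogonal direct summand. The complementary summand vanishes at all primes of height one. It is therefore zero, because $M$ is the intersection of its localizations. Thus $M$ presents $K$. Finally, the signature of $M(\omega)$ is $\pm\sigma_\omega(K)$ for all but finitely many $\omega$ \cite{powell}, so $M$ is balanced.
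\end{proof}

\begin{thm}\label{optthm}
Let $V$ be a Seifert matrix of size $2h$ and let $N\geq1$. There is a knot $K$ with Seifert matrix $V$ such that $g_4(nK)=\gZ(nK)$ for all $n\leq N$, and
\[
g_{st}(K)\geq\frac{\mu(K)}2-\frac{2h}N.
\]
\end{thm}

\begin{proof}
Realize $V$ by a disc with $2h$ bands. Let $K^0$ be its boundary, and let $C$ be the constant of (R1) for $K^0$. Choose an integer $\ell>N(C+2h)$. Let $J$ be the sum of $\ell$ trefoils, with the handedness for which $\sigma_\omega(J)\geq0$. Then $\sigma_\omega(J)=2\ell$ whenever $\operatorname{Re}\omega<\frac12$. So the average of $\sigma_\omega(J)$ over any non-trivial closed subgroup of $S^1$ is at least $\ell$.

Tie $J$ into every band without changing the framings, and call the resulting knot $K$. It has Seifert matrix $V$, and the meridians $\gamma_1,\dots,\gamma_{2h}$ of the bands generate $A_K$.

Let $\Sigma$ be a surface for $nK$ of genus $g=g_4(nK)\leq hn$, and let $W$ be its exterior. Fix a prime $p$ and put $G=H_1(W;\Lambda)\otimes\Z_{(p)}$. Say that one of the $n$ summands \emph{survives} if its Alexander module has non-zero image in $G$. Let $s$ be the number of surviving summands.

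\medskip
\noindent\textbf{Claim.} $s<n/N$.

\medskip
Consider the natural homomorphism $\varphi\colon\pi_1(W)\to G\rtimes\Z$. Trivialize the normal circle bundle of $\Sigma$ so that curves in $\Sigma\times\{1\}$ have linking number zero with $\Sigma$. These curves commute with a meridian, so their classes in $H_1(W;\Lambda)$ are killed by $t-1$. Multiplication by $t-1$ is onto on this finitely generated module, hence injective. So $\varphi$ kills these curves.

Attach to $W$ along $\Sigma\times S^1$ the product of $S^1$ with a handlebody bounded by $\Sigma\cup D^2$. This gives a $4$-manifold $X$ with boundary $Y_{nK}$, over which $\varphi$ extends. It has Euler characteristic $2g$, and its signature is zero by Novikov additivity. The group $H_1(X;\Z)\cong\Z$ is generated by a meridian. Applying (R3) to $X$ and this meridian shows that the first $L^2$-Betti number of $X$ vanishes. By duality the third vanishes as well, so the second is $2g$. Therefore $|\rho(nK,\varphi)|\leq2g$.

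The homomorphism $\varphi$ is metabelian. It therefore kills the longitudes of the summands, and it is abelian on the exterior of each copy of $J$. By (R4), $\rho(nK,\varphi)$ is a sum of $n$ invariants of $K^0$ and $2hn$ invariants of $J$. By (R2), the latter are non-negative. Each surviving summand has some $\varphi(\gamma_i)\neq1$, and the corresponding invariant of $J$ is at least $\ell$. Hence
\[
s\ell-nC\leq2g\leq2hn,
\]
and the claim follows.

If $n\leq N$, then $s=0$ for every $p$. So $A_{nK}\to H_1(W;\Lambda)$ is zero. Proposition \ref{propsurface} with $S=R$ and Corollary \ref{corfl} give $\gZ(nK)\leq g_4(nK)$, which proves the first assertion.

For general $n$, choose $p$ in a maximal ideal that attains $r(K)$. Remove the surviving summands by attaching to $\Sigma$ a cobordism of genus $sh$ that is a product outside balls containing them. We obtain a surface of genus $g+sh$ for $(n-s)K$. It satisfies the hypothesis of Proposition \ref{propsurface} with $S=R_{\Z_{(p)}}$. By the choice of $p$ and by Lemma \ref{lemcompare},
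\[
2(g+sh)\geq(n-s)\mu(K).
\]
Since $\mu(K)\leq2h$ and $s<n/N$, we get $g/n\geq\mu(K)/2-2h/N$.
\end{proof}

\begin{cor}\label{corrange}
Let $V$ be a Seifert matrix of size $2h$, and let $a$ be the maximal rank of a subgroup of $\Z^{2h}$ on which $V$ vanishes. The $4$-genera of the knots with Seifert matrix $V$ are exactly the integers from $h-a$ to $\gZ(V)$.
\end{cor}

\begin{proof}
Taylor \cite{taylor} showed that $h-a$ is the least $4$-genus of a knot with Seifert matrix $V$. His lower bound also holds for locally flat surfaces; see \cite{lm}. By Theorem \ref{optthm}, the greatest $4$-genus is $\gZ(V)$.

Two disc-and-band surfaces with the same Seifert matrix are related by delta moves on the cores of the bands \cite{ns}, and these moves preserve the matrix. A delta move can be carried out by cutting one band, performing an isotopy, and gluing the band back. So it changes $g_4$ by at most one, and every intermediate value occurs.
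\end{proof}

\section{Examples}\label{secex}

\subsection{Knots of small bridge number}

The group of a knot with bridge number $b$ is generated by $b$ meridians. Its Alexander module is then generated by $b-1$ elements, so $r(K)\leq b-1$.

\begin{cor}\label{corbridge}
If $K$ has bridge number $b$, then
\[
0\leq g_4(K)-\frac{\sh(K)}2<r(K)+8\leq b+7.
\]
\end{cor}

\begin{proof}
We have $\eta_\omega(K)\leq r(K)$. The signature at $\omega$ differs from the signature at nearby points by at most $\eta_\omega(K)$. Hence $\mu(K)\leq\sh(K)+2r(K)$, and Theorem \ref{mainthm} applies.
\end{proof}

Some error term is needed even for positive $3$-braid knots. Yanagida \cite{yanagida} found such knots with $g_4=\sh/2+1$.

Suppose now that $\omega\in S^1$ is a simple root of $\Delta_K$. Then exactly one eigenvalue of the Levine--Tristram form vanishes at $\omega$, and it changes sign there. Thus
\begin{equation}\label{eqsimple}
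|\sigma_\omega(K)|+\eta_\omega(K)=\max\{|\sigma_{\omega^-}(K)|,|\sigma_{\omega^+}(K)|\},
\end{equation}
where $\omega^\pm$ are nearby points on the two sides of $\omega$.

\begin{cor}\label{corexact}
Suppose that all roots of $\Delta_K$ on $S^1$ are simple. If $r(K)\leq\sh(K)$, then $g_{st}(K)=\sh(K)/2$. This applies in particular if $K$ has bridge number at most $3$ and $\Delta_K$ has a root on $S^1$.
\end{cor}

\begin{proof}
By \eqref{eqsimple}, $\mu(K)=\max\{r(K),\sh(K)\}$. So the two bounds on $g_{st}$ in Theorem \ref{mainthm} agree. If there is a root on $S^1$, the signature function jumps, and therefore $\sh(K)\geq2$.
\end{proof}

\subsection{Sums of torus knots}

\begin{cor}\label{cortorus}
Let $T(p_1,q_1),\dots,T(p_s,q_s)$ be non-trivial torus knots for which the products $p_iq_i$ are pairwise coprime. Then $g_{st}=\sh/2$ on the subgroup of the concordance group that they generate.
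\end{cor}

\begin{proof}
Let $K=\#_i\,x_iT(p_i,q_i)$ with $x_i\in\Z$. The Alexander module of $T(p_i,q_i)$ is cyclic, and its order $\Delta_i$ divides $(t^{p_iq_i}-1)/(t-1)$. By the Euclidean algorithm on the exponents, any two of these polynomials generate the unit ideal of $\Lambda$. Hence $r(K)=\max_i|x_i|$.

The roots of $\Delta_i$ are simple and lie on $S^1$. At such a root, $K$ has nullity $|x_i|$ and its signature jumps by $\pm2x_i$. So \eqref{eqsimple} holds for $K$, and $\sh(K)\geq|x_i|$. It follows that $\mu(K)=\sh(K)$.
\end{proof}

For instance, the unit ball of $g_{st}$ on the span of $T(3,4)$ and $T(5,7)$ is the polygon cut out by the signatures. The same holds for $T(3,7)$ and $T(2,5)$, the pair studied in \cite{livstable}.

\subsection{Twist knots}

The twist knot $K_n$, $n\geq1$, has Seifert matrix
$\left(\begin{smallmatrix}-1&1\\0&n\end{smallmatrix}\right)$.
Its Alexander module is $\Lambda/(nt^2-(2n+1)t+n)$. This polynomial has two positive real roots, neither on $S^1$. Hence $r(K_n)=\mu(K_n)=1$.

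\begin{cor}\label{cortwist}
For all $m,n\geq1$ we have $g_4(mK_n)<m/2+8$. Hence $g_{st}(K_n)\leq\frac12$ for every $n$, and $g_{st}(K_n)\to\frac12$ as $n\to\infty$.
\end{cor}

\begin{proof}
The upper bounds follow from Theorem \ref{mainthm}. For the limit, combine them with Iltgen's inequality $g_{st}(K_n)\geq\frac12-\frac6{2n+7}$ \cite{iltgen}.
\end{proof}

\end{document}
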